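# Rotation-invariant web bases for $\mathrm{SL}_r$ in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r$ we construct a basis of the $U_q(\mathfrak{sl}_r)$ tensor invariants that consists of planar webs and is preserved by rotation. The basis is indexed by rectangular tableaux, and rotation corresponds to promotion. It is unitriangular with respect to the canonical basis, its webs are reduced plabic graphs, and for $r=3$ it is Kuperberg's basis. Rotation-invariant web bases were previously known only for $r\le4$ and in Plücker degree two.

## 1. Introduction

Let $V$ be the vector representation of $U_q(\mathfrak{sl}_r)$. For $\mu\in\{0,\dots,r\}^n$ with $\sum\mu_i=rd$, put
$$\mathrm{Inv}(\mu)=\big(\textstyle\bigwedge^{\mu_1}V\otimes\cdots\otimes\bigwedge^{\mu_n}V\big)^{U_q(\mathfrak{sl}_r)}.$$
This includes dual factors, since $(\bigwedge^aV)^*\cong\bigwedge^{r-a}V$. We assume $0<d<n$, the other cases being trivial. The space is spanned by the invariants of *webs*, which are labelled graphs in a disk [CKM]. Its dimension is the size of the set $\mathrm{Tab}(\mu)$ of semistandard tableaux with $d$ rows, $r$ columns and content $\mu$.

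*Promotion*, written $\mathrm{pr}$, deletes the entries $n$ of a tableau, slides the others to the southeast, adds one to each, and fills the holes with $1$'s. Rhoades [Rho] proved that the long cycle permutes the dual canonical basis according to promotion, and deduced his cyclic sieving theorems. For $r\le3$ there is a visible explanation: promotion rotates the diagrams of a web basis [PPR]. Finding such a basis in higher rank has been a central problem about webs since Kuperberg's paper [Kup]; see the introduction of [GPPSS1].

### Previous results

Rotation-invariant web bases were known in these cases:

- $r=2$: noncrossing matchings.
- $r=3$: Kuperberg's non-elliptic webs [Kup].
- $r=4$: Gaetz, Pechenik, Pfannerer, Striker and Swanson [GPPSS1], extended to arbitrary irreducible factors by Enugandla and Gaetz [EG].
- $d=2$: Fraser [Fra]; see also [GPPSS2].

For general $r$, the web bases of Westbury, Fontaine and Elias [Wes, Fon, Eli] are not rotation-invariant. The dual canonical, Satake and theta bases are rotation-invariant [Rho, FK, SW], but are not given by webs. For recent accounts of the open case $r\ge5$, see [AS, BER].

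### New results

We call two webs *equivalent* if they differ by isotopy, contraction of two-valent vertices, and balanced square moves (§2.3). These operations preserve the invariant $[W]$ of a web, which is defined up to sign. Square moves already occur for $r=4$ in [GPPSS1]. Let $c_T$ be the canonical basis of $\mathrm{Inv}(\mu)$ given by skew Howe duality (§2.5).

**Theorem A.** *For every $r\ge2$ and every $\mu$, the construction of §5 assigns to each $T\in\mathrm{Tab}(\mu)$ a web $W_T$, well defined up to equivalence, with the following properties.*

1. *$W_{\mathrm{pr}(T)}$ is equivalent to the rotation of $W_T$ by one step.*
2. *For a suitable choice of signs and a partial order $\prec$,*
$$[W_T]\in c_T+\sum_{U\prec T}\mathbb N[q^{\pm1}]\,c_U.$$
*The $[W_T]$ form a basis of $\mathrm{Inv}(\mu)$, and a basis of the $\mathbb Z[q^{\pm1}]$-module spanned by all webs.*
3. *The graph of $W_T$ is a reduced plabic graph. Every web with $N$ faces is a $\mathbb Z[q^{\pm1}]$-combination of basis webs with at most $N$ faces.*
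4. *For $r=2$ and $r=3$, the $W_T$ are the noncrossing matchings and the non-elliptic webs.*
5. *$W_T$ is computed from $T$ in time polynomial in $n$ and $r$. The only tableau operations needed are promotion and adding or removing a first column.*

In particular, $\mathrm{pr}^k$ fixes $T$ exactly when rotation by $k$ steps fixes $W_T$ up to equivalence. So Rhoades's polynomials count symmetric webs for every rectangle.

**Corollary B.** *The invariant spaces of arbitrary tensor products of finite-dimensional irreducible (type 1) $U_q(\mathfrak{sl}_r)$-modules have bases of clasped webs that are preserved, up to sign, by cyclic rotation of the factors.*

Our description of the basis is recursive. We do not give a characterization by forbidden local configurations, and we do not claim that the basis coincides with those of [GPPSS1] or [Fra].

### Method

Following Fraser, Lam and Le [FLL], we view a web as a linear functional on the coordinate ring of the Grassmannian $\mathrm{Gr}(d,n)$. By work of Rhoades and Lam [Rho, Lam], each dual canonical basis element $b$ has a smallest positroid variety $\Pi(b)$ on which it is nonzero. We draw the web of $b$ on a plabic graph for $\Pi(b)$. The idea that promotion should determine the type of a plabic graph comes from [HR, GPPSS1].

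The difficulty is to simplify $b$ without choosing a base point on the circle. If $\Pi(b)$ is not a whole Grassmannian, it singles out a set of bridges that can be removed simultaneously. If it is a whole Grassmannian, then $b$ is divisible by the product of the cyclically consecutive Plücker coordinates, and we divide by that product. Both steps commute with rotation, and both can be undone on webs.

## 2. Preliminaries

### 2.1. Positroid varieties

Indices are taken modulo $n$. Let $R=\bigoplus_rR_r$ be the homogeneous coordinate ring of $\mathrm{Gr}(d,n)$. It is a unique factorization domain in which the Plücker coordinates $\Delta_I$ are pairwise non-associate primes.

Let $\le_j$ be the componentwise order on $d$-subsets induced by $j<j+1<\dots<j-1$. The Schubert variety $X^{(j)}_J$ is defined by $\Delta_I=0$ for all $I\not\ge_jJ$.

A *bounded affine permutation* is a bijection $f:\mathbb Z\to\mathbb Z$ with $f(i+n)=f(i)+n$, $\ i\le f(i)\le i+n$, and $\sum_{i=1}^n(f(i)-i)=dn$. Write
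$$f(\mathbb Z_{<j})=\mathbb Z_{<j}\sqcup\tilde I_j,\qquad \tilde I_j\subseteq[j,j+n-1],\tag{2.1}$$
and let $I_j$ be the reduction of $\tilde I_j$ modulo $n$. The sequence $(I_j)$ is the *necklace* of $f$, and it determines $f$. A cyclic sequence of $d$-subsets is a necklace if and only if $I_{j+1}\supseteq I_j\setminus\{j\}$ for all $j$ [Pos].

The *positroid variety* of $f$ is $\Pi_f=\bigcap_jX^{(j)}_{I_j}$. It is irreducible, each *necklace minor* $\Delta_{I_j}$ is nonzero on it, and its ideal is the sum of the ideals of these $n$ Schubert varieties [KLS, §5]. We write $R(\Pi)$ for its coordinate ring. The whole Grassmannian corresponds to $f(i)=i+d$.

A position $i$ is a *loop* if $f(i)=i$, a *coloop* if $f(i)=i+n$, and *active* otherwise.

### 2.2. Graphs and webs

A *graph* is a bipartite graph embedded in a disk, with black boundary vertices $1,\dots,n$ of degree at most one. It has $d$ more white vertices than internal black vertices. Its *faces* are the components of its complement in the disk. *Rotation* relabels boundary vertex $i$ as $i+1$.

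For $r\ge0$, an *$r$-web* is a pair $W=(G,m)$, where $m$ assigns nonnegative integer multiplicities to the edges of $G$, with sum $r$ at each internal vertex. Its *type* $\mu$ lists the multiplicities at the boundary. A $1$-web is a *matching*, and its *boundary* is the set of boundary vertices it covers. On a fixed graph, the sum of an $r$-web and an $r'$-web is an $(r+r')$-web.

For $r\ge2$, interpret an edge of multiplicity $a$ as $\bigwedge^aV$, and the two colours of vertex as the wedge product into $\bigwedge^rV$ and its dual. This gives $[W]\in\mathrm{Inv}(\mu)$, up to sign. Edges of multiplicity zero can be erased without changing $[W]$. Every web of [CKM] can be written in this bipartite form; see [FLL, §3] and [GPPSS1, §2].

Give each edge a variable weight $w_e$. There is a point $X_G(w)$ of the affine cone over $\mathrm{Gr}(d,n)$ with
$$\Delta_I(X_G(w))=\sum_{M\text{ a matching with boundary }I}w^M.$$
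For an $r$-web $W=(G,m)$ and $s\in R_r$, define
$$\langle W,s\rangle=\text{the coefficient of }w^m\text{ in }s(X_G(w)).$$

### 2.3. Moves

There are two moves on graphs.

- *Contraction* removes an internal two-valent vertex with two distinct internal neighbours and identifies those neighbours. On a web, the remaining multiplicities are kept.
- The *square move* applies to a face with vertices $v_1,\dots,v_4$ and edges $e_k=v_kv_{k+1}$. It replaces these edges by a smaller square $e'_k=v'_kv'_{k+1}$ and four legs $v_kv'_k$.

On an $r$-web, the square move is allowed only when the square is *balanced*, meaning $\sum_km(e_k)=r$. The new multiplicities are
$$m'(e'_k)=m(e_{k+2}),\qquad m'(v_kv'_k)=m(e_{k-1})+m(e_k).\tag{2.2}$$

Let $\approx$ be the equivalence relation on webs generated by these moves and isotopy. It preserves $\pm[W]$, by the relations of [CKM, §2]. Contraction follows from associativity and the tag relations. The balanced square move is the square switch $E^{(a)}F^{(b)}1_{(k,l)}=F^{(b)}E^{(a)}1_{(k,l)}$, valid when $k-l+a-b=0$. The sides of that square have multiplicities $a,\ k-b,\ b,\ r-l-b$.

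A graph is *reduced* if moves transform it into a reduced plabic graph in the sense of [Pos]. We draw a loop as an isolated boundary vertex, and a coloop as a boundary vertex joined to a white leaf. Both are called *lollipops*. We use the following known facts.

**(G1)** If $G$ has a matching, the closure of the image of $X_G$ in the Grassmannian is a positroid variety $\Pi_G$. Its dimension is at most the number of faces minus one, with equality if $G$ is reduced. Every positroid variety comes from a reduced graph, unique up to moves, and moves preserve $\Pi_G$. See [Pos, §§11–13, 16] and [FLL, §2].

**(G2)** If $G$ is reduced, each member of the necklace of $\Pi_G$ is the boundary of exactly one matching. See [PSW, Lemma 3.2] and [MS, §5].

Note that $\langle W,s\rangle$ depends only on the restriction of $s$ to $\Pi_G$.

Suppose $G$ is reduced and $\Pi_G=\mathrm{Gr}(d,n)$. Let $\theta_G$ be the sum of the $n$ matchings in (G2), and put
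$$\Phi=\prod_{j=1}^n\Delta_{\{j,\dots,j+d-1\}}.$$
Then
$$\Phi(X_G(w))=w^{\theta_G}.\tag{2.3}$$

**Lemma 1.** *Let $G,G'$ be reduced graphs for $\mathrm{Gr}(d,n)$, and let $k\ge0$. If $(G,m)\approx(G',m')$, then $(G,m+k\theta_G)\approx(G',m'+k\theta_{G'})$. In particular, $(G,k\theta_G)\approx(G',k\theta_{G'})$ always holds.*

*Proof.* It suffices to treat one move, and contraction is immediate. For a square move, let $M$ be one of the matchings in (G2). If $M$ used two sides of the square, switching to the other two would give a second matching of $G$ with the same boundary. If $M$ used no side, the inner square of $G'$ could be matched in two ways. Both contradict (G2).

So $M$ uses exactly one side and is a balanced $1$-web. Rule (2.2) sends it to the unique matching of $G'$ with the same boundary. The balance condition and (2.2) are additive, which proves the first claim. For $0$-webs every square is balanced, so (G1) gives $(G,0)\approx(G',0)$. This proves the second claim. ∎

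### 2.4. Bridges

To *add a bridge at $i$*, first lengthen the legs at $i$ and $i+1$: make each old boundary vertex internal, and join it through a new white vertex to a new boundary vertex. Then join the new white vertex on leg $i$ to the old vertex $i+1$. This last edge is the bridge. The operation adds one face.

Give the bridge weight $t$ and the other new edges weight $1$. Sorting matchings by whether they use the bridge shows that $X_G(w)$ is transformed by the map $\beta_i(t)$ with
$$\Delta_I\circ\beta_i(t)=\begin{cases}\Delta_I+t\,\Delta_{(I\setminus\{i+1\})\cup\{i\}}&\text{if }i+1\in I,\ i\notin I,\\ \Delta_I&\text{otherwise.}\end{cases}\tag{2.4}$$

**(G3)** If $G$ is reduced with permutation $h$, and $h(i)>h(i+1)$, then adding a bridge at $i$ gives a reduced graph with permutation $hs_i$ [MS, Lemma 8.2]. Here $s_i$ exchanges $i+kn$ and $i+1+kn$ for all $k$.

For a nonempty proper subset $A\subset\mathbb Z/n$, define
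$$\mathrm{head}(A)=\{i\in A:\ i-1\notin A\}.$$
This set $S$ is nonempty, its definition commutes with rotation, and the pairs $\{i,i+1\}$ for $i\in S$ are disjoint. So we can add bridges at all $i\in S$ at once. Write $\beta_t=\prod_{i\in S}\beta_i(t_i)$; the factors commute.

Let $W$ be an $r$-web of type $\mu$, and let $a\in\mathbb N^S$ satisfy $a_i\le\min(\mu_i,r-\mu_{i+1})$. Giving the bridges multiplicities $a_i$ determines a unique $r$-web $\mathrm{Br}_{S,a}W$ extending $W$. Its type has entries $\mu_i-a_i$ and $\mu_{i+1}+a_i$ at $i$ and $i+1$. By definition of the pairing,
$$\langle\mathrm{Br}_{S,a}W,s\rangle=\big\langle W,\ [t^a](s\circ\beta_t)\big\rangle.\tag{2.5}$$

### 2.5. Canonical bases

Let $c_T$ be the canonical basis of the $U_q(\mathfrak{gl}_n)$-module $V_q(r\omega_d)$, indexed in the usual way by semistandard $d\times r$ tableaux with entries at most $n$. At $q=1$, let $b_T\in R_r=V(r\omega_d)^*$ be the dual basis. Let $B$ be the set of all $b_T$ in all degrees, including $1\in R_0$. We use four known results.

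**(C1)** The automorphism $\rho:\Delta_I\mapsto\Delta_{I+1}$ of $R$ satisfies $\rho(b_T)=b_{\mathrm{pr}(T)}$. This is [Rho, Proposition 5.5], in the form given in [Lam, §2].

**(C2)** The element $b_T$ vanishes on $X^{(1)}_J$ unless the first column of $T$ is $\ge_1J$. The remaining elements of $B$ restrict to a basis of the coordinate ring of $X^{(1)}_J$. See [Kas1] and [Lam, §5.1].

**(C3)** Let $v$ be a canonical basis vector of extremal weight. As $x$ runs over the canonical basis of $U_q^-$, the nonzero vectors $xv$ are distinct canonical basis vectors [Kas2, §8.2].

**(C4)** The product and coproduct of $U_q^-$ have structure constants in $\mathbb N[q^{\pm1}]$ in the canonical basis [Lus, Theorem 14.4.13].

Quantum skew Howe duality identifies $\mathrm{Inv}(\mu)$ with the $\mu$-weight space of $V_q(r\omega_d)$ [CKM, §4]. The next lemma collects standard consequences.

**Lemma 2.** *Every web $W$ of type $\mu$ has a choice of sign for which $[W]=\sum_Ta_{W,T}(q)\,c_T$, where*
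$$a_{W,T}\in\mathbb N[q^{\pm1}],\qquad a_{W,T}(q^{-1})=a_{W,T}(q),\qquad a_{W,T}(1)=\langle W,b_T\rangle.$$

*Proof.* By [CKM, §5], every web is, up to sign, a ladder. That is, it is a product of divided powers $E_i^{(a)},F_i^{(a)}$ applied to the highest weight vector. The ladder may need extra uprights ending with labels $r$ or $0$. After moving these to the left and right ends respectively, the weight space lies in the $\mathfrak{gl}_n$-submodule generated by the highest weight vector. This submodule is $V_q(r\omega_d)$ with its canonical basis.

Divided powers act on the canonical basis by bar-invariant matrices over $\mathbb N[q^{\pm1}]$. For $F_i^{(a)}$ this follows from (C4). For $E_i^{(a)}$ it follows by the symmetry between highest and lowest weights [Lus, §21.1].

At $q=1$, the pairing of $[W]$ with $\Delta_{I_1}\cdots\Delta_{I_r}$ is, up to one global sign, the number of ways to write $m$ as an ordered sum of matchings with boundaries $I_1,\dots,I_r$ [FLL, §§4–5]. This number is $\langle W,\Delta_{I_1}\cdots\Delta_{I_r}\rangle$. The two sign choices agree, since Plücker monomials are nonnegative combinations of the $b_T$ by (C4). ∎

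## 3. The dual canonical basis on a positroid variety

Write $J|T$ for the tableau obtained by adding the column $J$ to the left of $T$. The next lemma is a form of the multiplicative property of flag minors (compare [Cal]).

**Lemma 3.** *If $J|T$ is semistandard, then $\Delta_Jb_T=b_{J|T}$ on $X^{(1)}_J$.*

*Proof.* Let $N^-$ be the lower unitriangular group and $e_J\in\bigwedge^d\mathbb C^n$ the coordinate vector. The orbit $N^-e_J$ is dense in $X=X^{(1)}_J$, and $\Delta_J=1$ on it. For homogeneous $s$, let $\psi(s)$ be the function $g\mapsto s(ge_J)$ on $N^-$. Then $\psi(\Delta_Js)=\psi(s)$, and $\psi(s)=0$ exactly when $s$ vanishes on $X$.

By (C3), each nonzero $\psi(b_U)$ belongs to the dual canonical basis of $\mathbb C[N^-]$. By (C2), those of a fixed degree are distinct. Expand $\Delta_Jb_T$ in the basis (C2) and apply $\psi$. The result is the single basis element $\psi(b_T)$. Hence $\Delta_Jb_T=b_U$ on $X$ for a single $U$.

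To identify $U$, embed $V_q((r+1)\omega_d)$ in the tensor product of $V_q(\omega_d)$ and $V_q(r\omega_d)$. Order the factors so that the induced embedding of crystals splits off the first column. The coefficient of $e_J\otimes c_T$ in the image of $c_{J|T}$ is nonzero, because it equals $1$ in the crystal limit. It lies in $\mathbb N[q^{\pm1}]$ by (C4), so it is nonzero at $q=1$.

Dually, $b_{J|T}$ occurs in $\Delta_Jb_T$. It is nonzero on $X$, so $U=J|T$. ∎

For a nonconstant $b=b_T$, define
$$I_j(b)=\big(\text{first column of }\mathrm{pr}^{1-j}(T)\big)+(j-1)\pmod n.$$
Inverse promotion deletes the $1$'s and slides the other entries up and to the left. An entry of the first column other than $1$ therefore stays in that column. So $I_{j+1}(b)\supseteq I_j(b)\setminus\{j\}$, and $(I_j(b))$ is a necklace. Let $\Pi(b)$ be its positroid variety.

For a positroid variety $\Pi$, let $B_\Pi$ be the set of elements of $B$ that are nonzero on $\Pi$, viewed in $R(\Pi)$. Part (a) below is a reformulation of Lam's theorem [Lam].

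**Proposition 4.** *Let $\Pi$ have necklace $(I_j)$, and put $D_j=\Delta_{I_j}$.*

*(a) $B_\Pi$ is a basis of $R(\Pi)$. A nonconstant $b\in B$ belongs to it if and only if $\Pi(b)\subseteq\Pi$.*

*(b) In $R(\Pi)$, we have $D_jB_\Pi=\{b\in B_\Pi\setminus\{1\}:I_j(b)=I_j\}$.*

*(c) If $s\in R(\Pi)$ and $\Psi s\in B_\Pi$ for some monomial $\Psi$ in the $D_j$, then $s\in B_\Pi$.*

*Proof.* (a) By (C1) and (C2), the ideal of $X^{(j)}_{I_j}$ is spanned by the $b$ with $I_j(b)\not\ge_jI_j$. The ideal of $\Pi$ is the sum of these ideals. The inequalities $I_j(b)\ge_jI_j$ hold for all $j$ exactly when $\Pi(b)\subseteq\Pi$.

(b) By (C1) we may take $j=1$. Apply Lemma 3 on $X^{(1)}_{I_1}\supseteq\Pi$, and use that $R(\Pi)$ is a domain.

(c) By (b), multiplication by $\Psi$ maps $B_\Pi$ injectively into itself. Expanding $s$ in $B_\Pi$ gives the claim. ∎

On tableaux, multiplying or dividing by $D_j$ means applying $\mathrm{pr}^{1-j}$, adding or removing the first column $I_j-(j-1)$, and applying $\mathrm{pr}^{j-1}$.

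**Deleting inactive positions.** The loops and coloops of $\Pi$ define a positroid variety containing $\Pi$, which is isomorphic to a Grassmannian on the active positions. Its positroid subvarieties are the positroid varieties of that smaller Grassmannian. Necklace minors are the same up to repetition, and graphs differ only by lollipops. So Proposition 4 remains valid after we delete the inactive positions and renumber the others cyclically. This proposition is all that §§4–5 use about $B$.

## 4. Removing bridges

Let $\Pi=\Pi_f$ have only active positions, and suppose $\Pi\ne\mathrm{Gr}(d,n)$. The set $\{i:f(i)<f(i+1)\}$ is nonempty by periodicity. It is proper because $f$ is not a translation. Put
$$S=\mathrm{head}\{i:f(i)<f(i+1)\},\qquad f'=f\prod_{i\in S}s_i,\qquad \Pi'=\Pi_{f'}.$$
Since $i<f(i)<i+n$ for all $i$, the permutation $f'$ is bounded. By (G1) and (G3), $\Pi$ is the closure of $\bigcup_t\beta_t(\Pi')$, and $\dim\Pi=\dim\Pi'+|S|$.

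The key point is that a basis element has a single lowest term in all the bridge variables at once, and that its coefficient is again a basis element.

**Proposition 5.** *Let $b\in B$ satisfy $\Pi(b)=\Pi$. There are unique $a=a(b)\in\mathbb N^S$ and $\bar b\in B_{\Pi'}$ such that*
$$b\circ\beta_t=t^a\big(\bar b+\text{terms of positive degree in }t\big)\quad\text{in }R(\Pi')[t].\tag{4.1}$$
*Moreover $\Pi(\bar b)=\Pi'$, and the map $b\mapsto(a,\bar b)$ is injective on $\{b:\Pi(b)=\Pi\}$.*

*Proof.* Uniqueness is clear. Let $I_j,I'_j$ be the necklaces of $f,f'$, and let $D_j,D'_j$ be their minors. By (2.1), $I'_j=I_j$ unless $j\in S+1$. For $i\in S$, the set $I'_{i+1}$ is obtained from $I_{i+1}$ by replacing $f(i)$ with $f(i+1)$. Hence $I'_{i+1}>_{i+1}I_{i+1}$, so $D_{i+1}$ vanishes on $\Pi'$. Also, neither $i$ nor $i+2$ lies in $S+1$.

**Step 1: the necklace minors.** We claim that on $\Pi'$,
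$$D_j\circ\beta_t=D_j\quad(j\notin S+1),\qquad D_{i+1}\circ\beta_t=t_i\,\frac{D_iD_{i+2}}{D'_{i+1}}\quad(i\in S).\tag{4.2}$$

If $j\ne i+1$, replacing $i+1$ by $i$ lowers a set in the order $\le_j$. By (2.4), $\beta_i(t_i)$ then preserves $X^{(j)}_{I_j}$ and fixes $D_j$ on it. This proves the first formula.

For the second formula, apply $\beta_i(t_i)$ first. The resulting point lies in $\Pi$, and by the same observation the other factors of $\beta_t$ do not change $D_{i+1}$. Since $i$ and $i+1$ are active, $I_{i+1}$ contains $i+1$ and not $i$. Thus
$$D_{i+1}\circ\beta_t=t_i\Delta_K\ \text{ on }\Pi',\qquad K=(I_{i+1}\setminus\{i+1\})\cup\{i\}.$$

It remains to show that $\Delta_KD'_{i+1}=D_iD_{i+2}$ on $\Pi'$. Put $u=f(i)$ and $v=f(i+1)$.

- If $u=i+1$, then $K=I_i$ and $I'_{i+1}=I_{i+2}$.
- If $v=i+n$, then $K=I_{i+2}$ and $I'_{i+1}=I_i$.
- Otherwise $i<i+1<u<v<i+n$, and $I_i=L\sqcup\{i,i+1\}$ for some $L$.

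In the last case the Plücker relation
$$\Delta_{L,i,u}\Delta_{L,i+1,v}=\Delta_{L,i,i+1}\Delta_{L,u,v}+\Delta_{L,i,v}\Delta_{L,i+1,u}$$
is the required identity, because its last factor is $D_{i+1}=0$. This proves (4.2).

**Step 2: factoring $b$ on $\Pi$.** Let $\Theta=\prod_{j\notin S+1}D_j$. We maintain an identity
$$\Psi\,b=y\prod_{i\in S}D_{i+1}^{a_i}\quad\text{on }\Pi,\tag{4.3}$$
where $\Psi$ is a power of $\Theta$ and $y\in\Theta B_\Pi\subseteq B_\Pi$. Start with $\Psi=\Theta$, $\ y=\Theta b$ and $a=0$.

Whenever $I_{i+1}(y)=I_{i+1}$ for some $i\in S$, Proposition 4(b) lets us divide $y$ by $D_{i+1}$. Replace $y$ by $\Theta\,(y/D_{i+1})$, replace $\Psi$ by $\Theta\Psi$, and increase $a_i$ by one.

By (4.2) and (4.3), $t^a$ divides $b\circ\beta_t$ in $R(\Pi')[t]$. This polynomial is nonzero because $b$ is nonzero on $\Pi$, and its degree in each $t_i$ is at most $\deg b$. So the process stops, with every $a_i\le\deg b$.

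At that point $I_j(y)\ne I_j$ for $j\in S+1$. For $j\notin S+1$ we have $I_j(y)=I_j$, by Proposition 4(b). Let $h$ be the permutation of $\Pi(y)$. By (2.1), for $i\in S$ the set $h(\mathbb Z_{<i+1})$ lies strictly between $f(\mathbb Z_{<i})$ and $f(\mathbb Z_{<i+2})$. Only two sets do so, and it is not $f(\mathbb Z_{<i+1})$. Therefore $h=f'$, and $y\in B_{\Pi'}$.

**Step 3: the lowest term.** Let $\bar b\in R(\Pi')$ be the coefficient of $t^a$ in $b\circ\beta_t$, and put $\Omega=\prod_{i\in S}(D_iD_{i+2})^{a_i}$. Composing (4.3) with $\beta_t$ and taking this coefficient gives
$$\Psi\,\bar b\prod_{i\in S}(D'_{i+1})^{a_i}=\Omega\,y\quad\text{on }\Pi'.\tag{4.4}$$
All factors other than $\bar b$ and $y$ are monomials in the necklace minors of $\Pi'$. Proposition 4(b,c) gives $\bar b\in B_{\Pi'}$. Since $t^a$ divides $b\circ\beta_t$, this proves (4.1).

**Step 4: injectivity.** Let $z\in B$ be the element equal to $\bar b\prod(D'_{i+1})^{a_i}$ on $\Pi'$. It depends only on $(a,\bar b)$.

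On $\Pi$, each of $\Psi z$ and $\Omega y$ is the restriction of an element of $B$. By (4.4), these two elements agree and are nonzero on $\Pi'$. By Proposition 4(a) they are the same element, so $\Psi z=\Omega y$ on $\Pi$. Now (4.3) gives
$$b=z\prod_{i\in S}\left(\frac{D_{i+1}}{D_iD_{i+2}}\right)^{a_i}\quad\text{on }\Pi,$$
which determines $b$.

**Step 5: the positroid of $\bar b$.** Let $Y$ be the closure of $\bigcup_t\beta_t(\Pi(\bar b))$. It is the variety of a graph with bridges added, so it is a positroid variety by (G1). By (4.1), $b$ is nonzero on $Y$, so $\Pi\subseteq Y$. Therefore
$$\dim\Pi'+|S|=\dim\Pi\le\dim Y\le\dim\Pi(\bar b)+|S|.$$
Since $\Pi(\bar b)\subseteq\Pi'$ and $\Pi'$ is irreducible, $\Pi(\bar b)=\Pi'$. ∎

## 5. The construction

For each $b\in B$ of degree $r\ge1$ we define an $r$-web $W_b$. Its type is the weight of $b$, and its graph is a reduced graph for $\Pi(b)$. The definition is by induction on $\dim\Pi(b)$, in all degrees at once.

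**Case 0: $\Pi(b)$ is a point.** On this point $b=\Delta_I^r$ for some $I$, by Proposition 4. Let $W_b$ consist of lollipops, with multiplicity $r$ at each position of $I$.

In the other two cases, first delete the inactive positions of $\Pi(b)$. At the end, restore them as lollipops, with multiplicity $r$ at the coloops.

**Case 1: $\Pi(b)$ is not the whole Grassmannian.** With $S$, $a$ and $\bar b$ as in §4, set
$$W_b=\mathrm{Br}_{S,a}W_{\bar b}.$$
By (2.4), the weight of $b$ is obtained from that of $\bar b$ by moving $a_i$ units from position $i$ to position $i+1$. Both weights have entries in $[0,r]$, so this web is defined and has the right type. Its graph is reduced for $\Pi(b)$, by (G3) and Proposition 5.

**Case 2: $\Pi(b)$ is the whole Grassmannian.** By Proposition 4(b), each of the distinct prime factors of $\Phi$ divides $b$. Write
$$b=\Phi^kb'$$
with $k=k(b)\ge1$ maximal. By Proposition 4(c), $b'$ is a basis element. By maximality of $k$, either $b'=1$ or $\Pi(b')$ is a proper subvariety.

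Form a web $(G,m)$ on a reduced graph for the whole Grassmannian as follows.

- If $b'=1$, take any such graph $G$, and $m=0$.
- If $b'\ne1$, start from $W_{b'}$. While the permutation $h$ of the current graph is not a translation, add bridges of multiplicity zero at all positions of $\mathrm{head}\{i:h(i)>h(i+1)\}$. By (G3) the graph stays reduced and the dimension increases, so the process stops.

Now set
$$W_b=(G,\ m+k\theta_G).$$
By (2.3), and by (2.5) with $a=0$, every $s$ of the same degree as $b'$ satisfies
$$\langle W_b,\Phi^ks\rangle=\langle W_{b'},s\rangle.\tag{5.1}$$
For $b'=1$ we read this with $\langle W_1,1\rangle=1$.

Finally, put $W_T=W_{b_T}$.

## 6. Proof of Theorem A

### Well-definedness and part (1)

The only choice in the construction is the graph in Case 2 when $b'=1$. By Lemma 1, different choices give equivalent webs. Equivalence is preserved by adding bridges, by inserting or deleting lollipops, and, by Lemma 1 again, by adding $k\theta_G$. So $W_b$ is well defined up to equivalence.

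By (C1), $\rho$ permutes $B$, and $\Pi(\rho b)$ is the rotation of $\Pi(b)$. Every step of the construction uses only the cyclic order of the positions. This holds for the active positions, the operation $\mathrm{head}$, the lowest term (4.1), the element $\Phi$ and the web $\theta_G$. By induction, the possible outputs for $\rho b$ are exactly the rotations of the possible outputs for $b$. Since $\rho(b_T)=b_{\mathrm{pr}(T)}$, part (1) follows.

### Part (2)

Fix the choices in the construction. For distinct $b,y\in B$ of the same positive degree, write $b\to y$ if $\langle W_b,y\rangle\ne0$. The graph of $W_b$ has variety $\Pi(b)$, so Proposition 4(a) gives
$$b\to y\quad\Longrightarrow\quad\Pi(y)\subseteq\Pi(b).\tag{6.1}$$

**Claim.** *We have $\langle W_b,b\rangle=1$ for every $b$, and the relation $\to$ has no directed cycle.*

The first assertion is clear in Case 0. It follows by induction from (2.5) and (4.1) in Case 1, and from (5.1) in Case 2.

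Suppose there is a cycle. By (6.1), all its members have the same positroid variety $\Pi$. Choose the cycle with $\dim\Pi$ minimal. A point supports only one basis element in each degree, so $\Pi$ is not a point.

*Suppose $\Pi$ falls under Case 1.* For an arrow $b\to y$ of the cycle, (2.5) gives
$$0\ne\langle W_b,y\rangle=\big\langle W_{\bar b},\ [t^{a(b)}](y\circ\beta_t)\big\rangle.$$
By (4.1) for $y$, this forces $a(y)\le a(b)$ componentwise. So $a$ is constant around the cycle, and the right side equals $\langle W_{\bar b},\bar y\rangle$. By the injectivity in Proposition 5, $\bar b\ne\bar y$. Hence $b\mapsto\bar b$ produces a cycle on $\Pi'$, contradicting minimality.

*Suppose $\Pi$ falls under Case 2.* We first show that each arrow $b\to y$ of the cycle has $k(y)\le k(b)$. If $b'=1$, this holds by degree. If $b'\ne1$ and $k(y)>k(b)$, then (5.1) gives
$$\langle W_b,y\rangle=\big\langle W_{b'},\ \Phi^{k(y)-k(b)}y'\big\rangle.$$
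The necklace of the proper subvariety $\Pi(b')$ has some $I_j\ne\{j,\dots,j+d-1\}$. The corresponding factor of $\Phi$ vanishes on $\Pi(b')$. So the pairing is zero, a contradiction.

Thus $k$ is constant around the cycle. The elements $b'$ are then distinct and have the same degree, so none equals $1$. By (5.1) they form a cycle on a proper subvariety, contradicting minimality. This proves the claim.

Let $U\prec T$ mean that there is a directed path from $b_T$ to $b_U$. By the claim, the matrix $\langle W_T,b_U\rangle$ is unitriangular for this order.

Now apply Lemma 2. An element of $\mathbb N[q^{\pm1}]$ that vanishes at $q=1$ is zero. One with value $1$ at $q=1$ is a power of $q$, and it equals $1$ if it is bar-invariant. This gives the expansion in part (2). Hence the $[W_T]$ form a basis of $\bigoplus_T\mathbb Z[q^{\pm1}]c_T$, and this module contains every web by Lemma 2.

### Part (3)

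The graph of $W_T$ is reduced by construction, so it has $\dim\Pi(b_T)+1$ faces.

Let $W=(G,m)$ have $N$ faces and $[W]\ne0$. By Lemma 2 and Proposition 4(a), $[W]$ is a combination of the $c_T$ with $\Pi(b_T)\subseteq\Pi_G$. By (6.1) and unitriangularity, it is a $\mathbb Z[q^{\pm1}]$-combination of the $[W_T]$ with the same indices. Each of these webs has at most $\dim\Pi_G+1\le N$ faces.

### Part (4)

By (2) and (3), $[W_T]$ is not a combination of webs with fewer faces. Erase its edges of multiplicity zero, which does not increase the number of faces.

For $r=2$, a closed loop could be removed at the cost of a scalar. For $r=3$, Kuperberg's relations express any web with a closed loop, a digon or a square face through webs with fewer faces. So $W_T$ is a noncrossing matching or a non-elliptic web, respectively. Those families are bases [Kup], so by counting they coincide with ours.

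### Part (5)

The necklace of $b_T$ is computed by promotion. Step 2 of Proposition 5, formula (4.4), and division by $\Phi$ use only multiplication and division by necklace minors. These are the column operations described after Proposition 4.

The loop in Step 2 runs at most $nr$ times, so all tableaux involved have $O(n^2r)$ columns. The recursion has depth at most $d(n-d)$, and each step adds at most $d(n-d)$ bridges. A reduced graph for the whole Grassmannian is built from lollipops by the same bridge procedure as in Case 2. The web $\theta_G$ is found by solving $n$ bipartite matching problems. This completes the proof of Theorem A. ∎

## 7. Proof of Corollary B

Let $\lambda^1,\dots,\lambda^p$ be partitions with fewer than $r$ rows. Let $\nu^j$ list the column lengths of $\lambda^j$ in weakly decreasing order, and let $\mu$ be the concatenation of the blocks $\nu^j$. Projecting each block onto its top irreducible summand gives a surjection
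$$\pi:\mathrm{Inv}(\mu)\to\big(V_q(\lambda^1)\otimes\cdots\otimes V_q(\lambda^p)\big)^{U_q(\mathfrak{sl}_r)}.$$
The images $\pi[W]$ are the *clasped webs*.

Let $L$ be the set of $i<n$ such that $i$ and $i+1$ lie in the same block. Let $\mathcal H$ be the set of $T\in\mathrm{Tab}(\mu)$ killed by the crystal operators $\tilde e_i$ for all $i\in L$. We show that $\{\pi[W_T]:T\in\mathcal H\}$ is a basis.

For a block $\nu$ of length $\ell$, skew Howe duality gives
$$\textstyle\bigotimes_i\bigwedge^{\nu_i}V\ \cong\ \bigoplus_\kappa V_q(\kappa')\otimes V_q^{\mathfrak{gl}_\ell}(\kappa)_\nu,$$
where $\kappa'$ is the conjugate partition. The top summand is $\kappa=\nu$. The other summands form exactly the $\nu$-weight space of the sum of the images of the $F_i$. Therefore $\ker\pi$ is the $\mu$-weight space of $\sum_{i\in L}F_iV_q(r\omega_d)$.

The image of $F_i$ is spanned by the $c_T$ with $\tilde e_iT\ne0$, a basic property of canonical bases [Lus, §§14.3–14.4]. So the $\pi(c_T)$ with $T\in\mathcal H$ form a basis, and the other $\pi(c_T)$ vanish. The transition matrix to the $\pi[W_T]$ with $T\in\mathcal H$ is a principal submatrix of the matrix in Theorem A(2). It is therefore unitriangular.

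Promotion intertwines $\tilde e_i$ with $\tilde e_{i+1}$, indices modulo $n$ [Lam, §2.4]. So rotation by a whole block carries $\mathcal H$ to the corresponding set for the rotated factors. Theorem A(1) gives the rotation invariance. ∎

Taking one-row partitions and $q=1$ gives a rotation-invariant web basis, up to sign, for the homogeneous coordinate ring of every Grassmannian $\mathrm{Gr}(r,p)$.

## 8. An example for $\mathrm{SL}_5$

Take $r=n=5$ and $\mu=(2,2,2,2,2)$, so $d=2$. For $d=2$, the basis $B$ consists of the noncrossing Plücker monomials. There are six of weight $\mu$: the five rotations of $b=\Delta_{12}^2\Delta_{34}\Delta_{35}\Delta_{45}$, and $\Phi$.

The tableau of $b$ has rows $11334$ and $22455$. Its necklace is $(12,24,34,45,25)$, so $f=[4,3,5,7,6]$ and $S=\{2,5\}$. On $\Pi'$ the positions $1$ and $3$ are loops, and
$$b\circ\beta_t=t_2^2t_5^2\,(\Delta_{24}\Delta_{45}\Delta_{25})\,\Delta_{25}^2.$$
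Case 2 now applies on the positions $\{2,4,5\}$, with $k=1$ and $b'=\Delta_{25}^2$. After contractions, $W_b$ is a tree. A black vertex is joined by edges of multiplicities $1,3,1$ to three white vertices, which are attached to the boundary sets $\{2,3\}$, $\{4\}$ and $\{5,1\}$.

For $W_\Phi$, triangulate a pentagon. Put a white vertex at each corner, joined to the boundary with multiplicity $2$, and a black vertex in each triangle. Join each black vertex to its three corners. The multiplicity at a corner is the number of sides of the pentagon cut off by the opposite side of the triangle. Flipping a diagonal is a balanced square move up to contractions, so this web is rotation-invariant up to equivalence.
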